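\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\Av}{\operatorname{Av}}

\title{Long-range correlations and the Einstein relation\\ for nongradient driven lattice gases at fixed field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study lattice gases at infinite temperature driven by a constant field $E$ that does not scale with the volume. The exchange rates along the field are arbitrary positive functions of finite range obeying local detailed balance. The exchanges across the field have rate one. The steady states are in general not explicit. For $d\ge3$ we prove the long-range correlations predicted by Garrido, Lebowitz, Maes and Spohn, in the following form: the pair correlation is not summable and is not $o(|x|^{-d})$. For an explicit choice of the rates this holds at every field and every density, in every translation invariant steady state. For almost every choice of the rates it holds in every thermodynamic limit, for an open dense set of densities and all small fields. For $d\ge2$ and all rates in the class we prove the Einstein relation, with the volume sent to infinity before the field is sent to zero. Where the second derivative of the mobility does not vanish, we also show that the thermodynamic limits tend to the equilibrium state and obey the Kubo formula.
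\end{abstract}

\section{Introduction}

A lattice gas on a torus that is pushed by a constant field $E$ settles in a state carrying a current. Katz, Lebowitz and Spohn \cite{KLS} observed that this state is the equilibrium one when the jump rates satisfy the gradient condition. For other rates it is in general unknown. In dimension $d\ge2$ and at high temperature, two things are expected of its thermodynamic limit; see \cite{GLMS} and \cite[Section II.1.4]{S}. It should be unique and homogeneous at each density. Moreover, unlike an equilibrium state, it should have a pair correlation that decays only as $|x|^{-d}$, like the potential of a quadrupole.

The second prediction rests on simulations, formal expansions and linearized fluctuating hydrodynamics \cite{GLMS,SZ}. Related anisotropic models without a current are studied in \cite{vB,CGLV,MR}. Long-range correlations can be computed exactly for the symmetric exclusion process between two reservoirs \cite{S83}, but there they disappear in the thermodynamic limit.

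Bertini, Faggionato and Gabrielli \cite{BFG} recall these conjectures and treat the weakly asymmetric regime, in which the field is of order $1/N$ on a torus of side $N$. For general mixing interactions they prove that the large deviations of the density in the steady state are those of equilibrium. In that regime, therefore, the rate function does not distinguish nongradient from gradient models.

When $E$ is fixed and $N\to\infty$, even the first order in $E$ is a problem. The Einstein relation, in the form of Ohm's law, asserts that the current is $\sigma(\rho)E+o(E)$, where the mobility $\sigma$ is the product of the diffusion coefficient and the compressibility. Entropy estimates describe the gas only up to distances of order $1/E$. They do not exclude that on larger scales it separates into regions of different densities, which would change the current at first order.

In this paper $E$ is fixed. We consider nearest neighbor dynamics as in \cite{BFG}, with two restrictions: the Hamiltonian vanishes, and the bonds orthogonal to the field have rate one. The rates along the field are arbitrary. We obtain three results.
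\begin{enumerate}
\item For $d\ge3$ and an explicit choice of rates, all nontrivial translation invariant steady states have long-range correlations, at every value of the field.
\item For $d\ge2$ and all rates in the class, the Einstein relation holds in the thermodynamic limit. If $\sigma''(\rho)\ne0$, all thermodynamic limits converge as $E\to0$ to the Bernoulli measure and satisfy the Kubo formula.
\item For $d\ge3$, long-range correlations at small fields are generic in the class.
\end{enumerate}
We know of no earlier proof of either phenomenon for a nongradient driven lattice gas at fixed field in $d\ge2$. The conjectures are not settled in full, however. We do not prove uniqueness at fixed $E$, nor a pointwise upper bound on the correlations. Our results on correlations exclude $d=2$ and rates that are symmetric in the transverse directions. The Ising lattice gas is not covered.

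The two restrictions make the transverse part of the equation for the density exactly linear. The stationarity equation for the pair correlation, which is also the starting point of the expansions in \cite{GLMS}, then closes when it is summed along the field. Its solution is a quadrupole whose amplitude is the difference of two nearest neighbor correlations. The difficulty is to show that this amplitude does not vanish in an unknown measure. For the first result we choose the rates so that it is comparable to the entropy dissipation. For the third we compute it by the Kubo formula.

For the second result we integrate the density along the field. On the scale $1/E$ the resulting height function nearly solves a viscous Hamilton--Jacobi equation. A comparison principle tolerates small errors at each step, as in the theory of monotone schemes \cite{BS}, and so carries this information to all larger scales. There are two obstacles. The noise across the field changes the mass of each line, so that no height function exists. We subtract from the density a linear functional of the noise, in the spirit of \cite{DD}, which we spread ballistically along the field to make its correlations summable. The errors, moreover, are small only in probability. We absorb them in a corrector given by a last passage problem, and obtain an exact subsolution. The role of the scale $1/E$ is familiar from the Einstein relation for a single particle \cite{LR,GMP}.

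\section{The model}

\subsection{The dynamics}

Let $d\ge2$. We write $x=(x_1,x^\perp)\in\Z\times\Z^{d-1}$ and $\Lambda_n=\{x:|x|_\infty\le n\}$. We denote by $\Delta_i$ the second difference in the direction $e_i$, and set $\Delta_\perp=\sum_{i\ge2}\Delta_i$ and $\Delta=\Delta_1+\Delta_\perp$. The same symbols are used in the continuum.

Configurations are elements $\eta$ of $\{0,1\}^{\Z^d}$, and those on the torus $(\Z/N\Z)^d$ are regarded as periodic ones. The shifts act by $(\tau_x\eta)_y=\eta_{x+y}$ and $\tau_xf=f\circ\tau_x$. For a bond $b$, let $\eta^b$ be $\eta$ with the two occupation numbers exchanged, and put $f^b(\eta)=f(\eta^b)$ and $\nabla_bf=f^b-f$. We write $\bar\eta_n$ for the average of $\eta$ on $\Lambda_n$, $\mu_\rho$ for the Bernoulli measure of density $\rho$, and
\[
\chi(\rho)=\rho(1-\rho),\qquad a_i=\eta_0-\eta_{e_i}.
\]

For $r\ge1$ let $\mathcal C_r$ be the set of strictly positive functions of $(\eta_y:y\in\Lambda_r\setminus\{0,e_1\})$. It is an open convex cone in a finite-dimensional space. Given $c\in\mathcal C_r$, put $c_1=c$ and $c_i=1$ for $i\ge2$. Given $E>0$, put
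\[
\lambda=\tanh(E/2),\qquad c^E_1=c\,(1+\lambda a_1),\qquad c_i^E=1\quad(i\ge2).
\]
The bond $b=\{x,x+e_i\}$ has the rates $c_b=\tau_xc_i$ and $c^E_b=\tau_xc^E_i$, and the generator is
\[
L_Ef=\sum_bc_b^E\,\nabla_bf .
\]
Since $(1+\lambda)/(1-\lambda)=e^E$, local detailed balance holds for the field $Ee_1$ and the zero Hamiltonian. These are the rates of \cite{BFG}, divided by $\cosh(E/2)$ on the bonds parallel to the field. The current across $\{0,e_1\}$ is
\[
j_E=c_1^Ea_1=ca_1+\lambda ca_1^2 .
\]

\subsection{Steady states}

A \emph{steady state} is a translation invariant probability measure $\nu$ such that $\nu(L_Ef)=0$ for every local $f$. Its pair correlation is $G_\nu(x)=\nu(\eta_0\eta_x)-\nu(\eta_0)^2$.

On the torus with $K$ particles there is a unique invariant measure $\nu^E_{N,K}$. We let $\mathcal G_{E,\rho}$ be the set of its weak limit points as $N\to\infty$ and $K/N^d\to\rho$. These \emph{thermodynamic limits} form a nonempty set of steady states of density $\rho$.

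\subsection{The mobility}

A \emph{form} is a family $u=(u_1,\dots,u_d)$ of functions such that $u_i$ is odd under the exchange on $\{0,e_i\}$. We put $\hat u=\sum_iu_i$ and $cu=(c_iu_i)_i$. Let $\mathcal H_\rho$ be the Hilbert space of forms with inner product $\langle u,v\rangle_\rho=\sum_i\mu_\rho(u_iv_i)$. A local function $g$ defines the form
\[
(dg)_i=\sum_x\nabla_{\{0,e_i\}}\tau_xg ,
\]
and $\mathcal E_\rho$ is the closure of the set of these forms. For a local form $u$,
\begin{equation}\label{ibp}
\langle dg,u\rangle_\rho=-2\sum_x\mu_\rho(\hat u\,\tau_xg).
\end{equation}
Thus $u\perp\mathcal E_\rho$ whenever $\hat u=h-\tau_yh$ with $h$ local. This applies to the form $\fa^k$ whose $k$th component is $a_k$ and whose other components vanish.

Let $w_\rho$ be the unique element of $\fa^1+\mathcal E_\rho$ such that $cw_\rho\perp\mathcal E_\rho$. The mobility and the diffusion coefficient along the field are
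\[
\sigma(\rho)=\tfrac12\min_{v\in\fa^1+\mathcal E_\rho}\langle cv,v\rangle_\rho=\tfrac12\langle cw_\rho,\fa^1\rangle_\rho,\qquad D=\sigma/\chi .
\]
This is the usual variational formula \cite{S,BFG}. The function $D$ lies between two positive constants. By a theorem of Bernardin \cite{Be}, recalled also in \cite{FGW}, it belongs to $C^\infty([0,1])$. We set $\Phi(\rho)=\int_0^\rho D$. We extend $\sigma$ and $\Phi$ to $\R$ so that $\sigma$ is Lipschitz and $\Phi'$ is continuous and lies between two positive constants.

\section{Main results}

\subsection{Long-range correlations at every field}

\begin{definition}
A steady state $\nu$ has \emph{long-range correlations} if
\[
\sum_x|G_\nu(x)|=\infty\qquad\text{and}\qquad\limsup_{|x|\to\infty}|x|^d\,|G_\nu(x)|>0 .
\]
\end{definition}

For a steady state $\nu$ put $s_i=\frac12\nu(a_i^2)$. For $y=(y_2,\dots,y_d)\in\Z^{d-1}$ define
\[
Q_\nu(y)=\int_{[-\pi,\pi]^{d-1}}e^{ik\cdot y}\,\frac{\sum_{i\ge2}s_i(1-\cos k_i)}{\sum_{i\ge2}(1-\cos k_i)}\,\frac{dk}{(2\pi)^{d-1}} .
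\]

\begin{proposition}\label{sumrule}
Let $d\ge3$, $c\in\mathcal C_r$, $E>0$, and let $\nu$ be a steady state.
\begin{itemize}
\item[(i)] As $|y|\to\infty$,
\[
Q_\nu(y)=\frac1{|\mathbb S^{d-2}|}\sum_{i\ge2}s_i\,\frac{|y|^2-(d-1)y_i^2}{|y|^{d+1}}+O(|y|^{-d}).
\]
\item[(ii)] If $\nu^E_{N,K}\to\nu$ along a sequence, then along that sequence, for every $y$,
\[
\sum_{x_1\in\Z/N\Z}\operatorname{Cov}_{\nu^E_{N,K}}\big(\eta_0,\eta_{(x_1,y)}\big)\longrightarrow Q_\nu(y).
\]
\item[(iii)] If $s_2\ne s_3$, then $\nu$ has long-range correlations.
\end{itemize}
\end{proposition}

The power $|y|^{1-d}$ in (i) is what one obtains by summing $|x|^{-d}$ along a line. When $s_2\neq s_3$, the variance of a macroscopic transverse Fourier mode of the density depends on its direction. This is in contrast with the local rate function found in \cite{BFG} for fields of order $1/N$.

\begin{theorem}\label{allfields}
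Let $d\ge3$. For $r\ge r_0(d)$ and $0<\eps\le\eps_0(d,r)$, consider the rates
\begin{equation}\label{rates}
c=1+\eps q,\qquad q=\sum_{k=1}^r\frac{r+1-k}{r}\,\big(\eta_{e_3+ke_1}-\eta_{e_2+ke_1}\big).
\end{equation}
For every $E>0$, every steady state that is not a mixture of $\mu_0$ and $\mu_1$ satisfies $s_2>s_3$. Consequently, every steady state with density in $(0,1)$ has long-range correlations.
\end{theorem}

\subsection{Linear response in the thermodynamic limit}

\begin{theorem}\label{einstein}
Let $d\ge2$, $r\ge1$ and $c\in\mathcal C_r$.
\begin{itemize}
\item[(i)] \emph{Einstein relation.} We have
\[
\lim_{E\downarrow0}\ \sup_{\rho\in[0,1]}\ \sup_{\nu\in\mathcal G_{E,\rho}}\Big|\frac{\nu(j_E)}E-D(\rho)\chi(\rho)\Big|=0 .
\]
\item[(ii)] \emph{Homogeneity and Kubo formula.} Let $\rho\in(0,1)$ and $\sigma''(\rho)\ne0$. For every local function $f$ and every local form $u$, as $E\downarrow0$ and uniformly in $\nu\in\mathcal G_{E,\rho}$,
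\[
\nu(f)\to\mu_\rho(f),\qquad\frac{\nu(\hat u)}E\to\tfrac12\langle w_\rho-\fa^1,u\rangle_\rho .
\]
\end{itemize}
\end{theorem}

Here $c$ need not be close to a constant. The proof gives the same conclusions for $\nu^E_{N,K}$ whenever $E\to0$ and $NE\to\infty$, however fast $N$ grows.

\subsection{Generic rates}

\begin{theorem}\label{generic}
Let $d\ge3$ and $r\ge1$. For Lebesgue almost every $c\in\mathcal C_r$ there is an open dense set of densities $\rho\in(0,1)$ with the following property. There is $E_0=E_0(c,\rho)>0$ such that, for $0<E<E_0$, every $\nu\in\mathcal G_{E,\rho}$ satisfies $s_2\ne s_3$ and has long-range correlations.
\end{theorem}

\section{Nongradient tools}

Throughout, $C$ denotes a constant that may change from line to line.

\subsection{Hellinger distances}

Let $m$ be a probability on $\{0,1\}^\Lambda$, with $\Lambda$ finite, and let $\pi$ be a permutation of $\Lambda$. Put
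\[
\hh_\pi(m)=\|\sqrt m-\sqrt{m\circ\pi}\|_{\ell^2},
\]
and write $\hh_b$ when $\pi$ is the exchange on $b$. The square of $\hh_\pi$ is convex in $m$. It does not increase when $m$ is replaced by its marginal on a set containing the sites moved by $\pi$. In infinite volume we define $\hh_\pi$ as the supremum over finite marginals. The triangle and Schwarz inequalities give $\hh_{\pi\pi'}\le\hh_\pi+\hh_{\pi'}$ and
\begin{gather}
|m(F)|\le\hh_\pi\,\|F\|_{L^2(m)}\quad\text{if $\pi$ is a transposition and }F\circ\pi=-F,\label{odd}\\
\big|\|F\|_{L^2(m)}-\|F\circ\pi\|_{L^2(m)}\big|\le\hh_\pi\|F\|_\infty,\qquad|m(F-F\circ\pi)|\le2\hh_\pi\|F\|_\infty.\label{perm}
\end{gather}

\subsection{Closed forms}

Call a form \emph{null} if it is a finite sum of local forms $u^{(k)}$ such that $\sum_k\tau_{x_k}\hat u^{(k)}=0$ for some sites $x_k$. We use Varadhan's characterization of closed forms \cite{V}, proved for Bernoulli measures in \cite{FUY}; see also \cite[Appendix 3]{KL} and \cite{BaS}.

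\begin{proposition}\label{closed}
Let $\rho\in(0,1)$. A form $v\in\mathcal H_\rho$ is orthogonal to all null forms if and only if $v\in\operatorname{span}\{\fa^1,\dots,\fa^d\}+\mathcal E_\rho$.
\end{proposition}

To compare with the usual statement, let $\eta^0,\dots,\eta^n=\eta^0$ be a cycle of exchanges in a box. The differences of the indicators of $\eta^{k-1}$ and $\eta^k$ are odd and add up to zero, so they define a null form. Orthogonality to all these forms says that the conditional expectation of $v$ on any box sums to zero along every cycle, that is, that $v$ is closed. The ``if'' part follows by summation by parts, as in \eqref{ibp}.

\subsection{Local equilibrium to first order}

Let $E\to0$ along a sequence and put $\ell=\lfloor1/E\rfloor$, so that $\ell\lambda\to1/2$. Let $m$ be a probability measure depending on $\ell$. For $\varphi\in C_c^\infty(\R^d)$ set
\[
m_\varphi(F)=\ell^{-d}\sum_x\varphi(x/\ell)\,m(\tau_xF).
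\]
We call the sequence \emph{admissible} if, for all $R$, all $\varphi$ and all local $g$,
\begin{equation}\label{adm}
\limsup\ \ell^{2-d}\sum_{b\subset\Lambda_{R\ell}}\hh_b(m|_{\Lambda_{R\ell}})^2<\infty,\qquad\ell\,m_\varphi(L_Eg)\to0 .
\end{equation}

\begin{lemma}\label{static}
Let $m$ be admissible and $\kappa\in(0,1)$. The following statements hold with constants independent of $\kappa$.
\begin{itemize}
\item[(i)] $\limsup\big|\ell\,m_\varphi(j_E)-m_\varphi(\sigma(\bar\eta_{\kappa\ell}))-m_{\partial_1\varphi}(\Phi(\bar\eta_{\kappa\ell}))\big|\le C\kappa$.
\item[(ii)] $\limsup m_\varphi\big((\bar\eta_{\kappa\ell}-\tau_{\lfloor\ell y\rfloor}\bar\eta_{\kappa\ell})^2\big)\le C|y|^2$ for $|y|\le1$.
\item[(iii)] Suppose that $m$ is translation invariant and converges weakly. Then its limit is a mixture $\int\mu_\rho\,\Pi(d\rho)$. For Lipschitz $P$ and local forms $u$,
\[
\limsup\Big|m(P(\bar\eta_{\kappa\ell}))-\int P\,d\Pi\Big|\le C\kappa,\qquad
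\ell\,m(\hat u)\to\frac12\int\langle w_\rho-\fa^1,u\rangle_\rho\,\Pi(d\rho).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We pass freely to subsequences. By \eqref{perm} and de Finetti's theorem, $m_\varphi\to\int\mu_\rho\,\Pi_\varphi(d\rho)$ for a finite signed measure $\Pi_\varphi$. By linearity we may assume $\varphi\ge0$.

\emph{Two blocks.} This step is a version of the estimate of \cite{GPV}. Let $|y|_\infty>2k$ and $F=\bar\eta_k-\tau_y\bar\eta_k$. Then $F^2$ is the average over $z\in\Lambda_k$ of $(\eta_z-\eta_{z+y})F$. Up to an error $|\Lambda_k|^{-1}$, this product is odd under the transposition of $z$ and $z+y$. By \eqref{odd},
\[
m(F^2)\le C\Av_{z\in\Lambda_k}\hh^2_{(z,z+y)}+Ck^{-d}.
\]
The transposition is a product of exchanges along a path of length $|y|_1$, each used at most twice. Averaging over translations and using \eqref{adm}, we get
\[
m_\varphi(F^2)\le C(|y|^2\ell^{-2}+k^{-d})\qquad\text{for }2k<|y|_\infty\le2\ell .
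\]
Letting $\ell\to\infty$ and then $k\to\infty$ gives (ii). It also gives
\begin{equation}\label{2b}
\limsup\Big|m_\psi(P(\bar\eta_{\kappa\ell}))-\int P\,d\Pi_\psi\Big|\le C\kappa
\end{equation}
for every test function $\psi$ and every Lipschitz $P$.

\emph{The limiting form.} By \eqref{odd} and \eqref{adm}, $|\ell\,m_\varphi(\hat u)|^2\le C\,m_\varphi(\sum_iu_i^2)$ for local forms $u$. Hence there is a form $\omega$ with $\int\|\omega\|_\rho^2\,d\Pi_\varphi<\infty$ such that
\[
\ell\,m_\varphi(\hat u)\to\int\langle\omega,u\rangle_\rho\,d\Pi_\varphi .
\]
For local $F$, a summation by parts yields
\begin{equation}\label{shift}
\ell\,m_\varphi(F-\tau_yF)\to\int\mu_\rho(F)\,d\Pi_{y\cdot\nabla\varphi}.
\end{equation}
The right side vanishes if $F$ is odd under an exchange, so odd functions may be shifted freely. It follows that
\begin{equation}\label{two}
\int\langle\omega,u\rangle_\rho\,d\Pi_\varphi=0\quad(u\text{ null}),\qquad
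\int\langle\fa^1+2\omega,c\,dg\rangle_\rho\,d\Pi_\varphi=0\quad(g\text{ local}).
\end{equation}
The second identity comes from the second condition in \eqref{adm} and $\ell\lambda\to1/2$.

We claim that both integrands vanish for $\Pi_\varphi$-almost every $\rho$. Let $\psi_n=\eta_{ne_1}\eta_{2ne_1}\cdots\eta_{pne_1}$ with $p$ fixed. If each piece $u^{(k)}$ of a null form $u$ is multiplied by $\tau_{-x_k}\psi_n$, we obtain for large $n$ null forms converging weakly to $\rho^pu$ in each $\mathcal H_\rho$. Similarly, $d(g\psi_n)\to\rho^pdg$ weakly. Indeed, the terms in which the exchange acts on a factor of $\psi_n$ come in pairs with opposite weak limits. All these forms are uniformly bounded. So \eqref{two} holds with any weight $\rho^p$, and the claim follows.

By Proposition \ref{closed}, $\omega\in\sum_k\alpha_k(\rho)\fa^k+\mathcal E_\rho$, where $2\chi\alpha_k=\langle\omega,\fa^k\rangle_\rho$. Since $c\fa^k=\fa^k\perp\mathcal E_\rho$ for $k\ge2$, the definition of $w_\rho$ gives
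\begin{equation}\label{omega}
\fa^1+2\omega=(1+2\alpha_1)w_\rho+2\sum_{k\ge2}\alpha_k\fa^k .
\end{equation}

\emph{The coefficients.} We test $\omega$ against the currents of the porous medium models \cite{GLT}. Write $\eta_n$ for $\eta_{ne_k}$ and $\tau$ for $\tau_{e_k}$. Fix $p\ge1$ and put $F_i=\eta_{-i}\cdots\eta_{-1}\,\eta_1\cdots\eta_{p-i}$. Then
\[
a_k\sum_{i=0}^{p-1}\eta_{-i}\cdots\eta_{-1}\,\eta_2\cdots\eta_{p-i}=\sum_{i=1}^p\tau F_i-\sum_{i=0}^{p-1}F_i=h-\tau h,
\]
where $h=\sum_{n=1}^p\tau^nF_p-\sum_{i=1}^{p-1}F_i$ has mean $\rho^p$. Regarded as a form with only a $k$th component, this function is orthogonal to $\mathcal E_\rho$. Its inner product with $\fa^k$ is $2\chi\,p\rho^{p-1}$. Thus \eqref{shift} gives
\begin{equation}\label{alpha}
\int2\chi\alpha_kP'\,d\Pi_\varphi=\int P\,d\Pi_{\partial_k\varphi}
\end{equation}
for polynomials $P$, and hence for all $P\in C^1([0,1])$. By \eqref{omega}, and by \eqref{alpha} with $P=\Phi$,
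\[
\ell\,m_\varphi(j_E)\to\frac12\int\langle\fa^1+2\omega,c\fa^1\rangle_\rho\,d\Pi_\varphi=\int\sigma\,d\Pi_\varphi+\int\Phi\,d\Pi_{\partial_1\varphi}.
\]
Together with \eqref{2b}, this proves (i). If $m$ is translation invariant, then $\Pi_{\partial_k\varphi}=0$. So all $\alpha_k$ vanish, and (iii) follows from \eqref{2b} and \eqref{omega}.
\end{proof}

\section{Long-range correlations}

\subsection{The sum along the field}

\begin{proof}[Proof of Proposition \ref{sumrule}]
The symbol defining $Q_\nu$ is smooth away from the origin. Near the origin it is the sum of $\sum_is_ik_i^2/|k|^2$ and a function whose derivatives of order $n$ are $O(|k|^{2-n})$. The latter has $d$ integrable derivatives and contributes $O(|y|^{-d})$. The inverse Fourier transform of $k_i^2/|k|^2$ is $-\partial_i^2$ of the Newtonian potential of $\R^{d-1}$. This proves (i).

On the torus let $F_y=N^{-1/2}\sum_{x_1}(\eta_{(x_1,y)}-K/N^d)$. Exchanges along the field leave $F_y$ unchanged, so $L_EF_y=\Delta_\perp F_y$. Moreover,
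\begin{equation}\label{product}
L_E(F_0F_y)=F_0L_EF_y+F_yL_EF_0+\sum_bc_b^E\,\nabla_bF_0\nabla_bF_y .
\end{equation}
The sum in (ii) is $\Gamma(y)=\nu^E_{N,K}(F_0F_y)$. Taking expectations in \eqref{product}, we find
\begin{equation}\label{poisson}
\Delta_\perp\Gamma=\sum_{i\ge2}s_i\,\Delta_i\delta_0 ,
\end{equation}
with the $s_i$ computed in $\nu^E_{N,K}$. Also $\sum_y\Gamma(y)=0$. Hence $\Gamma(y)$ is a Riemann sum, without the term $k=0$, of the integral defining $Q$. This proves (ii).

For (iii), suppose that $G_\nu$ is summable or is $o(|x|^{-d})$. Then $\Gamma(y)=\sum_{x_1}G_\nu(x_1,y)$ converges absolutely, and $\Gamma$ is summable or is $o(|y|^{1-d})$, respectively. Take $\varphi\in C_c^\infty(\R)$ with $\int\varphi^2=1$, and now let
\[
F_y=n^{-1/2}\sum_{x_1}\varphi(x_1/n)\big(\eta_{(x_1,y)}-\nu(\eta_0)\big).
\]
Then $\nu(F_0F_y)\to\Gamma(y)$ as $n\to\infty$, and in particular $F_y$ is bounded in $L^2(\nu)$. We have $\|L_EF_y-\Delta_\perp F_y\|_\infty\le Cn^{-1/2}$. The bonds along the field contribute $O(n^{-2})$ to the last sum in \eqref{product}. Therefore $\Gamma$ solves \eqref{poisson}. The function $\Gamma-Q_\nu$ is harmonic and vanishes at infinity, so $\Gamma=Q_\nu$. If $s_2\ne s_3$, the leading term in (i) is not identically zero. Then $Q_\nu$ is neither summable nor $o(|y|^{1-d})$, a contradiction.
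\end{proof}

\subsection{The sign of the amplitude}

\begin{proof}[Proof of Theorem \ref{allfields}]
Take $\eps\le1/(2r)$, so that $\frac12\le c\le\frac32$. Let $\nu$ be a steady state and put $\hh^2=\sum_i\hh_{\{0,e_i\}}(\nu)^2$. No constant below depends on $E$ or $\nu$.

\emph{Step 1: entropy dissipation.} We claim that
\begin{equation}\label{diss}
\hh^2\le-4\lambda\eps\,\nu(qa_1).
\end{equation}
We follow the entropy argument of \cite{Ho}. Let $g$ be the marginal of $\nu$ on $\Lambda_n$. Apply stationarity to $\log(g+\iota)$, use $\log t\le2(\sqrt t-1)$, and let $\iota\downarrow0$. This gives
\[
0\le\sum_{b\cap\Lambda_n\ne\emptyset}\nu\Big(c_b^E\big(\sqrt{g^b/g}-1\big)\Big).
\]
Each term is at most $C$, by the Schwarz inequality. If $b$ and the support of $c_b$ lie in $\Lambda_n$, the term equals $-\frac12\sum c_b(\sqrt{g^b}-\sqrt g)^2$, with the additional summand $-\lambda\nu(ca_1)$ when $b$ is parallel to the field. Divide by $|\Lambda_n|$ and let $n\to\infty$. Since $\nu(a_1)=0$, we obtain \eqref{diss}.

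\emph{Step 2: comparison with an exchangeable measure.} Let $\bar\nu$ be the average of $\nu$ over the permutations of $\Lambda_{r+1}$. For four distinct sites of this box put
\[
W=\tfrac12\,\bar\nu\big((\eta_x-\eta_{x'})^2(\eta_y-\eta_{y'})^2\big).
\]
Consider functions of the type
\begin{equation}\label{bil}
F=(\eta_x-\eta_{x'})\sum_{y\in\Lambda_{r+1}\setminus\{x,x'\}}\phi(y)\eta_y,\qquad\sum_y\phi(y)=0,\quad|\phi|\le2 .
\end{equation}
By exchangeability, $\bar\nu(F^2)=W\|\phi\|_2^2$. Hence \eqref{perm} gives
\[
\big|\|F\|_{L^2(\nu)}-\sqrt W\,\|\phi\|_2\big|\le C_r\hh .
\]
The function $qa_1$ is of this type. From \eqref{diss} and \eqref{odd} we get $\hh\le C_r\eps(\sqrt W+\hh)$. For small $\eps$ it follows that
\begin{equation}\label{rel}
\hh\le C_r\eps\sqrt W,\qquad\|F\|_{L^2(\nu)}=\sqrt W\,\big(\|\phi\|_2+O_r(\eps)\big).
\end{equation}
If $W=0$, then $\hh=0$. So $\nu=\int\mu_\rho\,d\Pi$ with $\int\chi^2d\Pi=0$, that is, $\nu$ is a mixture of $\mu_0$ and $\mu_1$. From now on assume $W>0$.

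\emph{Step 3: a lower bound on the dissipation.} Take $g=\eta_0\eta_{e_2}$ and $v=dg$. Each $v_i$ is of type \eqref{bil} with $\|\phi\|_2\le2$, and
\[
v_1=a_1\big[(\eta_{e_1+e_2}-\eta_{e_2})+(\eta_{e_1-e_2}-\eta_{-e_2})\big].
\]
The identity $\nu(L_Eg)=0$ reads
\[
-\lambda\eps\,\nu(qa_1v_1)=\nu(cv_1)+\sum_{i\ge2}\nu(v_i)+\lambda\,\nu(a_1v_1).
\]
The functions $\phi$ belonging to $qa_1$ and $v_1$ have scalar product $-1$. By polarization in \eqref{rel}, the left side is $\lambda\eps W(1+O_r(\eps))$. On the right, $cv_1$ and $v_i$ are odd. The function $a_1v_1$ is the sum of two terms that are odd under the exchanges on $\{\pm e_2,e_1\pm e_2\}$. For small $\eps$, all these odd functions have norm at most $4\sqrt W$ in $L^2(\nu)$. By \eqref{odd} there is a constant $A$, depending only on $d$ and not on $r$, such that
\begin{equation}\label{low}
\hh\ge\lambda\eps\sqrt W/A .
\end{equation}

\emph{Step 4: conclusion.} Put $t_k=\nu(\eta_0\eta_{e_2+ke_1})-\nu(\eta_0\eta_{e_3+ke_1})$, so that $t_0=s_3-s_2$. The choice \eqref{rates} gives
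\[
\nu(qa_1)=-\sum_{k=1}^r\frac{r+1-k}r\,(t_k-t_{k-1})=t_0-\frac1r\sum_{k=1}^rt_k .
\]
By translation invariance, $r^{-1}\sum_kt_k$ is the mean of
\[
(\eta_{e_2}-\eta_{e_3})\,\frac1{2r}\sum_{k=1}^r\big(\eta_{-ke_1}-\eta_{e_2+e_3+ke_1}\big).
\]
This function is of type \eqref{bil} with $\|\phi\|_2=(2r)^{-1/2}$. It is odd under the transposition of $e_2$ and $e_3$, which is a product of three exchanges. So for small $\eps$ its mean is at most $3\hh\sqrt{W/r}$. By \eqref{diss} and \eqref{low},
\[
t_0\le-\frac{\hh^2}{4\lambda\eps}+3\hh\sqrt{W/r}\le-\hh\sqrt W\Big(\frac1{4A}-\frac3{\sqrt r}\Big).
\]
This is negative when $r>144A^2$. Thus $s_2>s_3$, and Proposition \ref{sumrule}(iii) applies. Finally, a mixture of $\mu_0$ and $\mu_1$ with density $\rho\in(0,1)$ has $G_\nu\equiv\chi(\rho)>0$.
\end{proof}

\section{Hydrodynamic limit on the scale $1/E$}

In this section and the next we fix a sequence with $E\to0$ and $NE\to\infty$, and we put $\ell=\lfloor1/E\rfloor$. Limits and the words ``for large $\ell$'' refer to this sequence. Let $\PP$ be the law of the process $\eta(t)$ on the torus of side $N$. In this section the initial distribution is arbitrary, and all estimates are uniform with respect to it.

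\subsection{Local entropy estimate}

Let $Z$ be a functional of the path on $[0,\ell^2]$ with $1\le Z\le2$, and let $d\Q=Z\,d\PP/\E Z$. Bounds on expectations under all such $\Q$ imply bounds in $L^1(\PP)$, because
\begin{equation}\label{abs}
\E|Y|=2\,\E\big[Y(1+\mathbf 1_{Y>0})\big]-3\,\E Y .
\end{equation}
Let $m_t$ be the law of $\eta(t)$ under $\Q$. The next lemma adapts the method of Fritz \cite{Fr}.

\begin{lemma}\label{entropy}
For every $R$ and for large $\ell$,
\[
\int_0^{\ell^2}\sum_{b\subset\Lambda_{R\ell}}\hh_b(m_t|_{\Lambda_{R\ell}})^2\,dt\le C_R\,\ell^d .
\]
\end{lemma}

\begin{proof}
Boxes and distances are taken on the torus. For $b=\{x,x+e_i\}$ put $|b|=|x|_\infty$. Let $Z_t=\E[Z\mid\mathcal F_t]$, and let $\delta_bZ_t$ be the jump of this martingale caused by an exchange on $b$. Under $\Q$ that exchange has intensity $c_b^E(1+\delta_bZ_t/Z_{t-})$, which we write as $c_b(1+\theta_b)$. Since $\E\int\sum_bc_b^E(\delta_bZ_t)^2dt\le4$ and $\lambda\le1/\ell$,
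\begin{equation}\label{theta}
\int_0^{\ell^2}\sum_be^{-|b|/\ell}\,\E_\Q\theta_b^2\,dt\le C\ell^d .
\end{equation}

Let $g=g_n$ be the marginal of $m_t$ on $\Lambda_n$, and put $H_n=\sum g\log g$ and $X=\log(g^b/g)$. For $t>0$ the support of $m_t$ is a fixed set that is invariant under exchanges. Therefore
\[
\dot H_n=\sum_{b\cap\Lambda_n\neq\emptyset}\E_\Q\big[c_b(1+\theta_b)X\big].
\]
We use Young's inequality in the form $(1+\theta)X\le B\theta^2+B(e^{X/B}-1)$, valid for $B>0$.

If $|b|+r\le n$, we take $B=2$. The term of $b$ is then at most $C\,\E_\Q\theta_b^2-C^{-1}\hh_b(g_n)^2$.

Otherwise $|b|-1\le n<|b|+r$, and we take $B=\ell$. Let $f$ be the marginal on the union of $\Lambda_n$, $b$ and the support of $c_b$. On the configurations of that set, $f\le g$ and $\sum g\le C$. Pairing $\eta$ with $\eta^b$ and putting $v=e^{X/\ell}$, we have
\[
\ell\sum c_bf\,(v-1)=\ell\sum_{X>0}c_b\big[(f-f^b)(1-v^{-1})+f\,(v+v^{-1}-2)\big].
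\]
For $X>0$ we have $\ell(1-v^{-1})\le X$ and $\sqrt fX\le\sqrt{g^b}$. We also have $(f-f^b)_+\le2\sqrt f\,|\sqrt f-\sqrt{f^b}|$ and $\ell f(v+v^{-1}-2)\le Cg^b/\ell$. Let $\hh_b'=\hh_b(g_{|b|+r})$, which is at least $\hh_b(f)$. The term of $b$ is thus at most $C(\hh_b'+\ell^{-1}+\ell\,\E_\Q\theta_b^2)$.

Now sum over $n$ with the weights $\ell^{-1}e^{-n/\ell}$, and call the sum $H$. Put
\[
\mathcal D=\sum_n\ell^{-1}e^{-n/\ell}\sum_{|b|\le n-r}\hh_b(g_n)^2\ \ge\ C^{-1}\sum_be^{-|b|/\ell}(\hh_b')^2 .
\]
We obtain
\[
\dot H\le-C^{-1}\mathcal D+C\sum_be^{-|b|/\ell}\big(\ell^{-1}\hh_b'+\ell^{-2}+\E_\Q\theta_b^2\big).
\]
By the Schwarz inequality, the terms $\ell^{-1}\hh'_b$ are absorbed by half of the first term, at the price of a larger constant in front of $\ell^{-2}$. Since $|H|\le C\ell^d$, integration and \eqref{theta} give $\int_0^{\ell^2}\mathcal D\,dt\le C\ell^d$. The indices $n\ge R\ell+r$ yield the claim.
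\end{proof}

\subsection{The current}

Let $J_t(x)$ be the net number of jumps from $x$ to $x+e_1$ up to time $t$. Define
\[
\mathcal J^\ell_t(\varphi)=\ell^{-d-1}\sum_{x\in\Z^d}\varphi(x/\ell)J_{t\ell^2}(x),\qquad\|\varphi\|_*=\sum_{z\in\Z^d}\ \sup_{z+[0,1)^d}|\varphi| .
\]

\begin{lemma}\label{moments}
For $t\le1$ and large $\ell$ we have $\E|\mathcal J_t^\ell(\varphi)|\le C\sqrt t\,\|\varphi\|_*$. For every $\theta>0$ and large $\ell$ we have $\E\exp(\theta|\mathcal J^\ell_t(\varphi)|)\le C_\theta$ whenever $t\le1$ and $\|\varphi\|_*\le1$.
\end{lemma}

\begin{proof}
For the first bound we may assume that $|\varphi|\le1$ and that $\varphi$ is supported in $[0,1)^d$. Up to a martingale of variance $O(t\ell^{-d})$, $\mathcal J_t^\ell(\varphi)$ equals
\[
\ell^{-d-1}\int_0^{t\ell^2}\sum_x\varphi(x/\ell)\,\tau_xj_E\,ds .
\]
By \eqref{odd}, $|m_s(\tau_xj_E)|\le C(\hh_{\{x,x+e_1\}}+\ell^{-1})$. The bound follows from Lemma \ref{entropy} and \eqref{abs}.

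The second bound follows by the John--Nirenberg argument. Choose $t_0$ so that $\beta=C\sqrt{t_0}$ satisfies $9\beta\theta\le1$. By the strong Markov property, $\E|\mathcal J^\ell_\tau(\varphi)|\le2\beta$ for stopping times $\tau\le t_0$. So the level $8\beta$ is reached before time $t_0$ with probability at most $1/4$. For large $\ell$ the jumps are smaller than $\beta$, and iteration gives
\[
\PP\Big(\sup_{t\le t_0}|\mathcal J_t^\ell(\varphi)|>9n\beta\Big)\le4^{-n}.
\]
This bounds the exponential moment on $[0,t_0]$. The Markov property extends the bound to $[0,1]$.
\end{proof}

\subsection{Identification of the equation}

Put $\varrho^\ell_t(y)=\eta_{\lfloor\ell y\rfloor}(t\ell^2)$, an element of $L^\infty(\R^d;[0,1])$ with the weak* topology.

\begin{proposition}\label{hydro}
The processes $\varrho^\ell$ and $\mathcal J^\ell(\varphi)$, $\varphi\in C_c^\infty(\R^d)$, are tight on $[0,1]$. Every joint limit point is continuous in time and satisfies
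\begin{align}
\mathcal J_t(\varphi)&=\int_0^t\!\!\int\big[\sigma(\varrho)\varphi+\Phi(\varrho)\partial_1\varphi\big],\label{flux}\\
\partial_t\varrho&=\Delta_\perp\varrho+\partial_1^2\Phi(\varrho)-\partial_1\sigma(\varrho)\quad\text{in distributions}.\label{pde}
\end{align}
Moreover, $\E\int_0^1\!\int_B|\nabla\varrho|^2<\infty$ for bounded sets $B$.
\end{proposition}

\begin{proof}
Write $\nabla^-F(x)=F(x)-F(x-e_1)$. Conservation of particles reads
\begin{equation}\label{sde}
d\eta=\Delta_\perp\eta\,dt-\nabla^-dJ+dM,
\end{equation}
where $M$ is the martingale of the transverse exchanges. In $\int\varrho^\ell_t\varphi$ this martingale has variance $O(\ell^{-d})$. Tightness follows from Lemma \ref{moments} and Aldous' criterion. The jumps tend to zero, so the limits are continuous.

Fix $t>0$ and let $m$ be the average of $m_s$ over $s\in[0,t\ell^2]$. This sequence is admissible. The first condition in \eqref{adm} follows from Lemma \ref{entropy} and convexity. Dynkin's formula for $\ell^{-d}\sum_x\varphi(x/\ell)\tau_xg$ has a martingale of variance $O(\ell^{2-d})$, and so gives $m_\varphi(L_Eg)=O(\ell^{-2})$.

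By Lemma \ref{static}(i) and \eqref{abs}, the identity \eqref{flux} holds up to an error $C\kappa$ in $L^1$ if $\varrho$ is replaced by its averages on cubes of side $2\kappa$. Letting $\kappa\to0$ gives \eqref{flux}, and \eqref{sde} then gives \eqref{pde}. The gradient bound follows from Lemma \ref{static}(ii).
\end{proof}

\begin{corollary}\label{flat}
Start the process from $\nu^E_{N,K}$, and assume that these measures converge weakly. Then their limit is a mixture $\int\mu_\rho\,\Pi(d\rho)$, and $\varrho_0^\ell$ converges in law to a constant function whose value has law $\Pi$.
\end{corollary}

\begin{proof}
A limit point $\varrho$ has a translation invariant law, and $\varrho_0$ and $\varrho_1$ have the same law. By the gradient bound we may test \eqref{pde} with $\varphi\varrho$. The terms in which a derivative of $\varphi$ multiplies a function of $\varrho$ have mean zero. What remains is
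\[
\E\int_0^1\!\!\int\varphi\,\big[D(\varrho)(\partial_1\varrho)^2+|\nabla_\perp\varrho|^2\big]=0 .
\]
So $\varrho$ is constant in space, and then in time by \eqref{pde}. The measures $\nu^E_{N,K}$ are admissible by the previous proof, so Lemma \ref{static}(iii) identifies the law of the constant.
\end{proof}

\section{The height function}

Fix $\delta\in(0,1)$. On lattice functions define
\[
T_t=e^{t\ell^2\Delta_\perp},\qquad S=e^{\delta^2\ell^2\Delta}.
\]
Let $\Sigma_kF(x)=\sum_{i=1}^kF(x+ie_1)$ for $k\ge0$, and $\Sigma_kF(x)=-\sum_{i=k+1}^0F(x+ie_1)$ for $k<0$. Thus $\Sigma_k\nabla^-F=F(\cdot+ke_1)-F$. We also write $F^*(x)=\max_{0\le k\le\ell}F(x+ke_1)$. Put
\[
\tilde\eta_n=S\eta(n\ell^2),\qquad I_n=S\int_{n\ell^2}^{(n+1)\ell^2}T_{n+1-s/\ell^2}\,dJ_s,\qquad\xi_n=S\int_{n\ell^2}^{(n+1)\ell^2}T_{n+1-s/\ell^2}\,dM_s .
\]
By \eqref{sde},
\begin{equation}\label{step}
\tilde\eta_{n+1}=T_1\tilde\eta_n-\nabla^-I_n+\xi_n .
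\end{equation}

We shall prove lower bounds on the current. If $(\eta,J)$ is replaced by $(1-\eta,-J)$, then \eqref{flux}--\eqref{sde} keep their form, with $-\sigma(1-\cdot)$ and $-\Phi(1-\cdot)$ in place of $\sigma$ and $\Phi$. No argument below uses the sign of $\sigma$, so each bound has a \emph{mirror image}.

\subsection{One step}

For $p\in[0,1]$ define
\[
\Psi_{n,p}=\max_{|k|\le\ell/\delta}\big\{\Sigma_k(\tilde\eta_n-p)-\delta k^2/\ell\big\}\ \ge0 .
\]
Since $|\tilde\eta_n-p|\le1$, the maximum over all $k\in\Z$ is the same.

\begin{lemma}\label{onestep}
There is a constant $C_0$, independent of $\delta$, such that the fields
\[
X_n=\max_{p\in[0,1]}\big[\sigma(p)-C_0\delta-\ell^{-1}I_n-\ell^{-1}T_1\Psi_{n,p}\big]_+
\]
satisfy $\E\exp(\theta X_0^*(0))\to1$ for every $\theta>0$, uniformly in the initial configuration.
\end{lemma}

\begin{proof}
An integration by parts in time gives
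\[
\ell^{-1}I_0(x)=\mathcal J^\ell_1(k_1^x)-\int_0^1\mathcal J^\ell_s(\partial_sk^x_s)\,ds,\qquad k_s^x(y)=\ell^d\,(ST_{1-s})(x,\lfloor\ell y\rfloor),
\]
where the kernels are those of $\Z^d$. By standard heat kernel estimates, $k_s^x$, $\partial_sk_s^x$ and $\ell$ times their differences in $x_1$ are bounded in $\|\cdot\|_*$. The first two converge in this norm to their Gaussian counterparts when $x/\ell$ converges. By Lemma \ref{moments} and Jensen's inequality, $\ell^{-1}I_0(x)$ and $\nabla^-I_0(x)$ have bounded exponential moments of all orders. Hence so does $X_0^*(0)$, and $\ell^{-1}I_0$ is tight in the uniform topology on the rescaled segment $[0,1]e_1$. It remains to show that $X^*_0(0)\to0$ in probability, for arbitrary initial configurations.

Let $\varrho$ be a limit point as in Proposition \ref{hydro}. We now use $T_t$ and $S$ for the continuum operators $e^{t\Delta_\perp}$ and $e^{\delta^2\Delta}$. Put
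\[
\mathcal I_t=\int_0^tT_{t-s}\big[\sigma(\varrho_s)-\partial_1\Phi(\varrho_s)\big]ds,\qquad h_0(y)=\int_0^{y_1}\varrho_0(u,y^\perp)\,du,\qquad h_t=T_th_0-\mathcal I_t .
\]
For $u\in\R$ and $p\in[0,1]$, consider the bounded function
\[
B(y^\perp)=\max_{z\in\R}\big\{Sh_0(u+z,y^\perp)-pz-\delta z^2\big\}.
\]
The limits of $\ell^{-1}I_0$ and $\ell^{-1}\Psi_{0,p}$ at $(u,y^\perp)$ are $S\mathcal I_1$ and $B-Sh_0$. The second convergence is locally uniform, and uniform in $p$. It is therefore enough to prove the deterministic inequality
\begin{equation}\label{goal}
Sh_1(u,\cdot)\le T_1B-\sigma(p)+C_0\delta .
\end{equation}

By \eqref{pde} and Duhamel's formula, $\partial_1h=\varrho$ and
\[
\partial_th=\Delta_\perp h+\partial_1\Phi(\partial_1h)-\sigma(\partial_1h).
\]
In particular $|\partial_1\mathcal I_t|\le1$. The mollification of $\mathcal I_t$ in $y_1$ at scale $\sqrt t$ is bounded by $C\sqrt t$. Hence $|\mathcal I_t|\le C\sqrt t$, and so $|h_{\delta^2}-Sh_0|\le C\delta$. For $t\in[\delta^2,1]$ and $z=y_1-u$ set
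\[
\psi=T_{t-\delta^2}B+pz+\delta e^tz^2-\sigma(p)(t-\delta^2)+C_1\delta(1+t).
\]
If $C_1$ is large, then $\psi\ge h$ at time $\delta^2$. Also $\psi$ is a supersolution, since
\[
\partial_1\Phi(\partial_1\psi)-\sigma(\partial_1\psi)+\sigma(p)\le C\delta(1+|z|)\le\delta e^tz^2+C_1\delta .
\]

The function $v=h-\psi$ has a bounded positive part, which vanishes for large $|z|$. It satisfies $\partial_tv\le\Delta_\perp v+\partial_1P+P'$ with $P\,\partial_1v\ge C^{-1}(\partial_1v)^2$ and $|P'|\le C|\partial_1v|$. Mollify this inequality in space, and test it with $e^{-\sqrt{1+|y^\perp|^2}}$ times the positive part of the mollified $v$. The functions $\partial_1v$, $P$ and $P'$ are bounded on the relevant strip, so their mollifications converge in the weighted $L^2$ space. In the limit, the function $Y(t)=\int e^{-\sqrt{1+|y^\perp|^2}}\,v_+^2$ satisfies $Y(t)\le C\int_{\delta^2}^tY$. Thus $h_1\le\psi(1,\cdot)$, and applying $S$ gives \eqref{goal}.
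\end{proof}

\subsection{Removal of the transverse noise}

From now on the process is stationary, with time in $\R$ and marginal $\nu^E_{N,K}$. Put $\bar\rho=K/N^d$. For an integer $a\ge0$ let $U_a$ be uniform on $\{0,\dots,a\ell\}$, and define the operators
\[
\mathsf A_aF=\mathbf E\,F(\cdot+U_ae_1),\qquad\mathsf B_aF=\mathbf E\,\Sigma_{U_{a+1}}F-\mathbf E\,\Sigma_{U_a}F .
\]
Then $\mathsf A_0$ is the identity and $\nabla^-\mathsf B_a=\mathsf A_{a+1}-\mathsf A_a$. Set
\[
z_n=\sum_{a\ge0}\mathsf A_aT_a\,\xi_{n-1-a},\qquad y_n=\sum_{a\ge0}\mathsf B_aT_{a+1}\,\xi_{n-1-a}.
\]
The field $\xi_n$ has zero sum on each hyperplane $\{x_1=\text{const}\}$, so these series converge geometrically for fixed $N$. By construction,
\[
z_{n+1}=T_1z_n+\nabla^-y_n+\xi_n .
\]
Summing \eqref{step} along a line parallel to the field and iterating backward, we see that $\tilde\eta_n-\bar\rho-z_n$ has zero sum on every such line. Let $f_0$ be its primitive at $n=0$, normalized to have zero sum on each line, and define
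\begin{equation}\label{height}
f_{n+1}=T_1f_n-I_n-y_n .
\end{equation}
This is our height function. It is periodic, and $\nabla^-f_n=\tilde\eta_n-\bar\rho-z_n$ for all $n\ge0$.

The next lemma shows that the fields $z_n$ and $y_n$ are small along every path. Put
\[
Y_n(x)=\ell^{-1}\max_{0\le k\le\ell}\max\big\{|\Sigma_kz_n(x)|,\,|y_n(x+ke_1)|\big\}.
\]

\begin{lemma}\label{noise}
For every $\theta>0$ and large $\ell$, for all $j\ge1$, all distinct times $n_1,\dots,n_j$ and all sites $x^1,\dots,x^j$,
\[
\E\exp\Big(\theta\sum_{i=1}^jY_{n_i}(x^i)\Big)\le2^j .
\]
\end{lemma}

\begin{proof}
Here the constants depend on $\delta$. The sum $\sum_iY_{n_i}(x^i)$ is the maximum of $(4\ell+4)^j$ stochastic integrals $\int\sum_x\psi_s(x)\,dM_s(x)$ with deterministic integrands. For $s\in[n\ell^2,(n+1)\ell^2)$, the function $\psi_s$ is a sum over the indices $i$ with $a=n_i-1-n\ge0$. Each summand is $\pm\ell^{-1}$ times the product of a longitudinal kernel and a transverse one.

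Before it is periodized and smoothed, the longitudinal kernel is that of $\mathsf B_a$ or of $\Sigma_k\mathsf A_a$. It is bounded by $2/(a+1)$ and supported on an interval of at most $2(a+1)\ell$ sites. Its squared $\ell^2$ norm on $\Z/N\Z$ is therefore at most $C\ell\,[(a+1)^{-1}+\ell/N]$.

The transverse kernel is the heat kernel at a time $t\ell^2$ with $t\ge a+\delta^2$. By Parseval's identity, in which the zero mode does not contribute, the squared norm of its gradient is at most
\[
C(t\ell^2)^{-(d+1)/2}e^{-t\ell^2/N^2}.
\]
Since $d\ge2$, we obtain $\|\nabla_\perp\psi_s\|_2\le C\ell^{-1-d/2}\sum_{i:\,n_i>n}\omega_{n_i-1-n}$, where
\[
\omega_a=\big[(a+1)^{-1/2}+(\ell/N)^{1/2}\big](a+1)^{-3/4}e^{-a\ell^2/2N^2},\qquad\sum_{a\ge0}\omega_a\le C .
\]
Hence $\|\nabla_\perp\psi_s\|_2\le C\ell^{-1-d/2}$ and $\int\|\nabla_\perp\psi_s\|_2^2\,ds\le Cj\ell^{-d}$.

Take $\beta=\ell^{d/2}$. For large $\ell$ the jumps of $\beta\int\psi\,dM$ are at most one, so the exponential martingale gives $\E\exp(\beta\int\psi\,dM)\le e^{Cj}$. Therefore $\E\exp(\beta\sum_iY_{n_i}(x^i))\le(C\ell)^j$. By Jensen's inequality the expectation in the lemma is at most $(C\ell)^{j\theta/\beta}$, which is at most $2^j$ for large $\ell$.
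\end{proof}

\subsection{An exact subsolution}

For $p\in[0,1]$ introduce the monotone operator
\[
\mathcal M_pF=T_1\max_{|k|\le\ell/\delta}\big\{F(\cdot+ke_1)-(p-\bar\rho)k-\delta k^2/\ell\big\}-\ell\sigma(p).
\]
From \eqref{height} and the definition of $X_n$, for all $p$,
\begin{equation}\label{scheme}
f_{n+1}\le\mathcal M_pf_n+C_0\delta\ell+\ell\,\mathsf e_n,\qquad
\mathsf e_n=X_n+\ell^{-1}|y_n|+\ell^{-1}T_1\max_{|k|\le\ell/\delta}|\Sigma_kz_n| .
\end{equation}
We have
\[
\mathsf e_n^*\le X_n^*+Y_n+2\sum_{|i|\le2+1/\delta}T_1Y_n(\cdot+i\ell e_1).
\]
Apply Lemma \ref{onestep} with the Markov property to the first term, and Lemma \ref{noise} to the others. By the inequalities of H\"older and Jensen, for every $\theta$ and large $\ell$,
\begin{equation}\label{path}
\E\exp\Big(\theta\sum_{i=1}^j\mathsf e^*_{n_i}(x^i)\Big)\le2^j
\end{equation}
for all $j$, all distinct times and all sites.

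Define the corrector by $\zeta_0=0$ and
\[
\zeta_{n+1}=\Big[\mathsf e_n-\delta+T_1\max_{|k|\le\ell/\delta}\zeta_n(\cdot+ke_1)\Big]_+ .
\]

\begin{proposition}\label{subsol}
The functions $F_n=f_n-\ell\zeta_n$ satisfy
\begin{equation}\label{exact}
F_{n+1}\le\mathcal M_pF_n+(C_0+1)\delta\ell\qquad\text{for all }p\in[0,1].
\end{equation}
For every $R$, we have $\sup_{n,x}\E\max_{|k|\le R\ell}\zeta_n(x+ke_1)\to0$.
\end{proposition}

\begin{proof}
Inequality \eqref{exact} follows by subtracting $\ell\zeta_{n+1}$ from \eqref{scheme}.

Let $v_1=x^\perp,v_2,\dots$ be a transverse random walk with kernel $T_1$, independent of the gas, with expectation $\mathbf E$. By induction on $n$,
\[
\max_{|k|\le R\ell}\zeta_n(x+ke_1)\le\mathbf E\max_{0\le j\le n}\ \max_{u_1,\dots,u_j}\ \sum_{i=1}^j\big(\mathsf e_{n-i}(u_i,v_i)-\delta\big),
\]
where $|u_1-x_1|\le R\ell$ and $|u_{i+1}-u_i|\le\ell/\delta$. Replace $u_i$ by $\ell\lfloor u_i/\ell\rfloor$ and $\mathsf e$ by $\mathsf e^*$. There remain at most $(2R+2)(2/\delta+3)^j$ sequences of length $j$. By Jensen's inequality and \eqref{path}, the exponential moment of order $\theta$ of the left side is at most
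\[
1+(2R+2)\sum_{j\ge1}\big(2(2/\delta+3)e^{-\theta\delta}\big)^j .
\]
This is at most $2$ if $\theta$ is large. Hence, for large $\ell$, the mean of the left side is at most $\theta^{-1}\log2$. Since $\theta$ is arbitrarily large, the claim follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{einstein}]
Every element of $\mathcal G_{E,\rho}$ can be approximated, on any finite set of local functions and to any accuracy, by measures $\nu^E_{N,K}$ with $N\ge E^{-2}$. It therefore suffices to prove the statements along an arbitrary sequence with $E\to0$, $NE\to\infty$ and $\bar\rho\to\rho$. We write $\nu=\nu^E_{N,K}$ and assume, as we may, that $\nu\to\int\mu_p\,\Pi(dp)$.

We regularize $F_n$ by a sup-convolution \cite{LL}. Let $\gamma\ge0$ be such that $[\bar\rho-\gamma,\bar\rho+\gamma]\subset[0,1]$. Put
\[
\mathcal K(u)=\gamma\big(\sqrt{u^2+\ell^2/\delta^2}-\ell/\delta\big),
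\]
so that $|\mathcal K'|\le\gamma$ and $0\le\mathcal K''\le\delta/\ell$. For real $v$ let
\[
V_n(v,x^\perp)=\max_{u\in\Z}\big\{F_n(u,x^\perp)-\mathcal K(u-v)\big\}.
\]
This function is periodic and Lipschitz in $v$. Its derivative $V_n'$ equals $\mathcal K'(u-v)$ for almost every $v$, where $u$ is a maximizer.

Apply \eqref{exact} at a maximizer $u$ for $V_{n+1}(v,x^\perp)$, with $p=\bar\rho+\mathcal K'(u-v)$. Since
\[
\mathcal K(u+k-v)\le\mathcal K(u-v)+(p-\bar\rho)k+\delta k^2/\ell ,
\]
we obtain
\[
V_{n+1}\le T_1V_n-\ell\,\sigma(\bar\rho+V'_{n+1})+(C_0+1)\delta\ell .
\]
Let $\Av$ denote the spatial average, which is preserved by $T_1$. We have $\Av V_n\ge\Av F_n-1$ and $\E\Av V_0<\infty$. By \eqref{height}, $\E\Av f_n=-n\ell^2\nu(j_E)$, while $\E\Av\zeta_n$ is bounded in $n$. Summing over $n$ and letting $n\to\infty$ with $\ell$ and $N$ fixed, we find
\begin{equation}\label{key}
\limsup_{n\to\infty}\frac1n\sum_{i=1}^n\E\Av\sigma(\bar\rho+V_i')\le\ell\,\nu(j_E)+(C_0+1)\delta .
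\end{equation}

\emph{The Einstein relation.} With $\gamma=0$, \eqref{key} reads $\sigma(\bar\rho)\le\ell\nu(j_E)+(C_0+1)\delta$. Its mirror image is the opposite bound. Since $\delta$ is arbitrary and $\ell E\to1$, this proves (i).

\emph{Homogeneity.} By the mirror argument we may assume $\sigma''(\rho)>0$. Choose $\gamma>0$ so small that $\sigma''\ge2\beta>0$ on $[\rho-2\gamma,\rho+2\gamma]\subset(0,1)$. Since $\Av V_i'=0$, inequality \eqref{key} and part (i) show that for large $\ell$ there is $n$ with
\[
\E\Av(V_n')^2\le C\delta/\beta ,
\]
where $C$ does not depend on $\delta$.

Choose $(v,x^\perp)$ uniformly at random, independently of the gas. With probability at least $1-4C\delta/(\beta\gamma^2)$ we have $|V_n'|\le\gamma/2$. The maximizer $u$ then satisfies $|u-v|\le\ell/\delta$. By maximality,
\[
F_n(u\pm\ell,x^\perp)-F_n(u,x^\perp)\le\gamma\ell .
\]
Consider the segment of half-length $3\ell/\delta$ around $(v,x^\perp)$. The maxima of $\zeta_n$ and $Y_n$ on it tend to zero in probability, by Proposition \ref{subsol} and Lemma \ref{noise}. So does the oscillation of $\tilde\eta_n$, by Corollary \ref{flat}. All three statements are uniform in $n$. The two differences above are therefore
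\[
\pm\ell\,\big(\tilde\eta_n(\lfloor v\rfloor,x^\perp)-\bar\rho\big)+o(\ell)
\]
in probability. By Corollary \ref{flat} again, the law of $\tilde\eta_n(\lfloor v\rfloor,x^\perp)$ converges to $\Pi$. We conclude that
\[
\Pi\big(\{p:|p-\rho|>2\gamma\}\big)\le4C\delta/(\beta\gamma^2).
\]
Letting $\delta\to0$ and then $\gamma\to0$ shows that $\Pi$ is the point mass at $\rho$. Thus $\nu\to\mu_\rho$. The Kubo formula now follows from Lemma \ref{static}(iii).
\end{proof}

\section{Generic rates}

Let $d\ge3$. Let $u$ be the form with $u_2=-\eta_{-e_3}a_2$, $u_3=\eta_{-e_2}a_3$ and all other components zero. Every translation invariant measure satisfies $\nu(\hat u)=s_3-s_2$. Set
\[
b(\rho;c)=\tfrac12\langle w_\rho-\fa^1,u\rangle_\rho .
\]

\begin{lemma}\label{b}
For fixed $\rho\in(0,1)$, the functions $\sigma(\rho;\cdot)$ and $b(\rho;\cdot)$ are real analytic on $\mathcal C_r$, and $b(\rho;\cdot)$ is not identically zero. For fixed $c$, the function $b(\cdot\,;c)$ is continuous on $(0,1)$.
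\end{lemma}

\begin{proof}
\emph{Analyticity.} Let $P$ be the orthogonal projection on $\mathcal E_\rho$. Then $w_\rho=\fa^1-(PcP)^{-1}P(c\fa^1)$, where the inverse is taken on $\mathcal E_\rho$. This expression is analytic in $c$. For $c=1+\eps\eta_{e_2}$ it gives
\begin{equation}\label{deriv}
\frac{db}{d\eps}\Big|_{\eps=0}=-\tfrac12\langle\eta_{e_2}\fa^1,Pu\rangle_\rho .
\end{equation}

\emph{Nonvanishing.} We compute $Pu$. To an even, finitely supported function $\psi$ on $\Z^d\setminus\{0\}$ associate the form $v^\psi=dg$, where $g=\frac12\sum_y\psi(y)\eta_0\eta_y$. Explicitly,
\[
v_i^\psi=a_i\sum_{y\ne0,e_i}\big[\psi(y-e_i)-\psi(y)\big](\eta_y-\rho).
\]
Let $\mathcal Q$ be the Dirichlet form of the graph $\Z^d\setminus\{0\}$. Then
\[
\langle v^\psi,v^{\psi'}\rangle_\rho=2\chi^2\mathcal Q(\psi,\psi'),\qquad\langle u,v^\psi\rangle_\rho=-2\chi^2\big[\psi(e_2)-\psi(e_3)\big].
\]
Since $d\ge3$, Sobolev's inequality shows that the completion of this space of functions under $\mathcal Q$ consists of functions vanishing at infinity. Let $U$ be its element such that $\mathcal Q(U,\psi)=\psi(e_2)-\psi(e_3)$ for all $\psi$.

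We claim that $Pu=-v^U$. Expand local functions in the variables $\eta_x-\rho$. The map $g\mapsto dg$ preserves the degree, and it vanishes in degrees zero and one. In degree two its range consists of the forms $v^\psi$. The form $u+v^U$ is orthogonal to every $v^\psi$. It is the sum of a form of degree two and of $\rho(\fa^3-\fa^2)$, which is orthogonal to $\mathcal E_\rho$. The claim follows, and \eqref{deriv} becomes
\[
\frac{db}{d\eps}\Big|_{\eps=0}=\chi^2\big[U(e_2-e_1)-U(e_2)\big].
\]

The function $U$ is odd under the interchange of the second and third coordinates, so $2U(e_2)=\mathcal Q(U,U)>0$. It is harmonic away from $\pm e_2$ and $\pm e_3$. Its positive maximum is attained, because it vanishes at infinity. At a harmonic point the maximum would propagate along a half-line parallel to $e_1$, which is impossible. So the maximum is attained only at $\pm e_2$, and the derivative is strictly negative.

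\emph{Continuity.} Let $\rho_n\to\rho$. Along a subsequence, the functionals $\langle w_{\rho_n},\cdot\rangle_{\rho_n}$ converge on local forms to $\langle v,\cdot\rangle_\rho$ for some $v\in\mathcal H_\rho$. The form $v$ is orthogonal to the null forms and to all $c\,dg$, and $\langle v,\fa^k\rangle_\rho=2\chi\,\delta_{1k}$. By Proposition \ref{closed}, $v=w_\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
A real analytic function on $\mathcal C_r$ that is not identically zero vanishes only on a null set. This applies to $b(\rho;\cdot)$ for each rational $\rho\in(0,1)$. It also applies to $2\sigma(\frac{\rho+\rho'}2)-\sigma(\rho)-\sigma(\rho')$ for rational $\rho\neq\rho'$, because $\sigma=\chi$ when $c=1$.

Let $c$ lie outside these countably many null sets. Then $\sigma$ is affine on no interval, and $b$ vanishes at no rational point. So the set where $\sigma''\ne0$ and $b\ne0$ is open and dense in $(0,1)$. For $\rho$ in this set, Theorem \ref{einstein}(ii) gives
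\[
s_3-s_2=b(\rho;c)\,E+o(E),
\]
uniformly on $\mathcal G_{E,\rho}$. This is nonzero for small $E>0$, and Proposition \ref{sumrule}(iii) completes the proof.
\end{proof}

\end{document}
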